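# The first critical field of a three-dimensional superconductor without nondegeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Román conjectured that the first critical field of the three-dimensional Ginzburg–Landau model is $|\log\varepsilon|/(2R)+O(1)$, where $R$ is the value of the isoflux problem. This was known when that problem has a unique nondegenerate maximizer. We prove that the conjecture holds if and only if the isoflux problem has a maximizing curve. In particular, it holds for every ball-like solid of revolution in an axial field. It fails in general: we construct smooth applied fields for which the correction has order $|\log\varepsilon|^{1/5}$. We also prove an optimal bound on the total vortex length, with no assumption on the isoflux problem.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain whose closure is diffeomorphic to a ball. Let $H$ be a smooth divergence-free field on $\mathbb R^3$, not identically zero in $\Omega$. For $h\ge0$ consider
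$$
GL(\mathbf u,\mathbf A)=\int_\Omega \frac12|\nabla\mathbf u-i\mathbf A\mathbf u|^2+\frac{(1-|\mathbf u|^2)^2}{4\varepsilon^2}+\frac12\int_{\mathbb R^3}|\operatorname{curl}\mathbf A-hH|^2 ,
$$
where $\mathbf u\in H^1(\Omega;\mathbb C)$ and $\mathbf A\in H^1_{\rm loc}(\mathbb R^3;\mathbb R^3)$. Put $L=|\log\varepsilon|$. Throughout, $\varepsilon$ is small, and the constants $c,C>0$ do not depend on $\varepsilon$ or $h$.

Minimizing under the constraint $|\mathbf u|=1$ gives the Meissner state $(e^{ih\phi_0},hA_0)$, with energy $h^2J_0$. In $\Omega$ one has $Z:=A_0-\nabla\phi_0=\operatorname{curl}B_0$, with $B_0\in C^2(\overline\Omega)$ normal to $\partial\Omega$ [R2]. Adding to $B_0$ the gradient of a suitable function vanishing on $\partial\Omega$, we get $B\in C^1(\overline\Omega)$ with
$$\operatorname{curl}B=Z,\qquad B=0\ \text{ on }\partial\Omega .$$
We extend $B$ by zero to a Lipschitz field on $\mathbb R^3$.

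A nonconstant oriented Lipschitz curve in $\overline\Omega$ is *admissible* if it is closed or has both ends on $\partial\Omega$. Writing $|\gamma|$ for length, the *isoflux problem* and the leading-order critical field are
$$
R=\sup_{\gamma\text{ admissible}}\frac1{|\gamma|}\int_\gamma B>0,\qquad H^0=\frac{L}{2R}.
$$
It is not known that vortices appear at a single threshold, so we define
$$
\begin{aligned}
H^-&=\inf\{h\ge0:\text{ some minimizer has a zero in }\Omega\},\\
H^+&=\sup\{h\le 2H^0:\text{ some minimizer has no zero in }\Omega\}.
\end{aligned}
$$

### Previous results

Baldo, Jerrard, Orlandi and Soner [BJOS] identified the first critical field up to $o(L)$. Román [R2] proved that $H^-\ge H^0-C\log L$, which has remained the best general lower bound. He conjectured, after Theorem 1.3 of the arXiv version, that
$$H_{c_1}=H^0+O(1).\tag{1}$$

Román, Sandier and Serfaty treated the case of a unique nondegenerate maximizer. In [RSS1] they proved that the vorticity is bounded for $h\le H^0+K\log L$, and obtained (1) in special geometries. They also observed that a maximizing curve need not exist. In [RSS2] they found $H_{c_1}$ up to $o(1)$.

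Uniqueness and nondegeneracy are essential to those proofs. The computations of Barnafi, Labarca-Figueroa and Román [BLR] indicate that both fail even for an elongated ellipsoid in a uniform field.

### New results

Let $M$ denote the total vortex length of a minimizer, that is, the length of Román's approximation of its vorticity (Theorem A below).

**Theorem 1.** For every $\Omega$ and $H$ as above:

**(a)** $H^0-C\le H^-\le H^+\le H^0+C\sqrt L$.

**(b)** If $R$ is attained by an admissible curve, then $H^\pm=H^0+O(1)$. Otherwise $H^\pm-H^0\to+\infty$ as $\varepsilon\to0$.

**(c)** For $h\le2H^0$, every minimizer satisfies $M\le C\big(1+(h-H^0)_+\big)$.

**Corollary.** If $\Omega$ is a solid of revolution and $H$ is constant and parallel to its axis, then $H^\pm=H^0+O(1)$.

Let $\|x\|$ be the distance from $x\in\mathbb R$ to $\mathbb Z$.

**Theorem 2.** Given $\Omega$ and $\alpha\in\mathbb R$, put $w=\min_{q\in\mathbb N,\,q\ge1}\big(q+L\|q\alpha\|^2/q^2\big)$. There is a smooth divergence-free field $H$, independent of $\varepsilon$, such that
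$$cw-C\log L\le H^--H^0\le H^+-H^0\le Cw ,$$
and such that minimizers satisfy $M\ge c(h-H^0)$ whenever $Cw\le h-H^0\le H^0$.

If $\alpha$ is badly approximable, for example the golden ratio, then
$$cL^{1/5}\le H^\pm-H^0\le CL^{1/5},$$
and for $h\le 2H^0$ every minimizer with a zero has $M\ge cL^{1/5}$.

For rational $\alpha$, $w$ is bounded, so Theorem 1(c) is optimal. For badly approximable $\alpha$, the vortex length is already unbounded at nucleation.

The arXiv version of [R2, Theorem 1.3] states the upper bound $H_{c_1}\le H^0+C$ without assuming that $R$ is attained. Theorem 2 shows that this assumption is necessary. The test curve used there is an $\varepsilon$-dependent almost maximizer, and such curves need not have bounded length. When $R$ is attained, that upper bound is due to Román; we include a proof for completeness.

We do not know whether the exponent $1/2$ in (a) is optimal, or whether $R$ can fail to be attained for a uniform field.

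### Method

We follow the idea of Alama, Bronsard and Millot [ABM], who studied planar vortices concentrating on a curve of maxima of a potential. At the critical field, the self-energy of the vortices cancels against the potential. What remains is a long-range energy, quadratic in the total vorticity, which controls the vorticity however degenerate the set of maxima is. (The quadratic bound goes back to [SS1].) We also borrow their device of prescribing the potential and deducing the applied field.

In the plane, the $\log L$ error is removed by growing the vortex balls. In three dimensions we replace this step by a decomposition of the energy over scales. Lemma 4 shows that an almost optimal vortex cycle carries the full energy of a straight filament at each scale. Other borrowed tools are credited where they are used.

## 2. Preliminaries and the main inequality

Let $d_\Omega$ be the distance to $\partial\Omega$, let $\Omega_s=\{x\in\Omega:d_\Omega(x)>s\}$, and let $\mathbb B_s(x)$ denote a ball. Write
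$$e_\varepsilon(u)=\tfrac12|\nabla u|^2+\tfrac1{4\varepsilon^2}(1-|u|^2)^2,\qquad j(u)=(iu,\nabla u).$$

For a Lipschitz path put
$$\Phi(\gamma)=R^{-1}\int_\gamma B,\qquad \delta(\gamma)=|\gamma|-\Phi(\gamma).$$
Thus $\delta\ge0$ on admissible curves. A *cycle* $\Gamma$ is a finite sum of admissible curves. We write $M,\Phi,\delta$ for the sums of $|\gamma|,\Phi(\gamma),\delta(\gamma)$ over its components, so that $M=\Phi+\delta$. We also regard $\Gamma$ as a vector measure.

Set $u=e^{-ih\phi_0}\mathbf u$ and $A=\mathbf A-hA_0$. Choose the gauge in which $\operatorname{div}A=0$ and $\|A\|_{6}+\|\nabla A\|_2\le C\|\operatorname{curl}A\|_2$. Román's splitting [R2] reads
$$
G:=GL-h^2J_0=F-h\langle\mu,B\rangle+\frac{h^2}2\int_\Omega(|u|^2-1)|Z|^2.\tag{2}
$$
Here $F=F(u,A)$ is the functional $GL$ with $h=0$, and $\mu=\operatorname{curl}\big(j(u)+(1-|u|^2)A\big)$.

We use two published estimates.

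**Theorem A** ([R1, Theorem 1.1], in the form used in [R2, §1.2]). If $F\le KL^2$, there is a cycle $\Gamma$ such that
$$|\langle\mu-2\pi\Gamma,X\rangle|\le L^{-150}\|X\|_{C^{0,1}}$$
for all Lipschitz fields $X$ normal to $\partial\Omega$, and
$$F\ge\pi M(L-C\log L)-L^{-7}.\tag{3}$$

**Theorem B** ([SS2, Theorem 4.1]). There are universal constants $\eta_0,C_0$ with the following property. Let $O\subset\mathbb R^2$ be open, $\eta<\eta_0$, $\mathcal E=\int_Oe_\eta(v)\le\eta^{-1/2}$ and $C_0\eta^{1/4}<s<1$. Then finitely many disjoint closed discs of total radius $s$ cover $\{|v|\le\frac12\}\cap O_\eta$. Let $d_i$ be the degree of $v$ around the $i$-th disc if that disc lies in $O_\eta$, and $0$ otherwise. Then $D=\sum|d_i|\le C_0\mathcal E/|\log\eta|$, and the energy in the discs is at least $\pi D\big(\log\frac{s}{\eta D}-C_0\big)$.

Our main inequality removes the term $M\log L$ from (3) and adds a quadratic term.

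**Theorem 3.** Let $u\in C^1(\Omega)$, $|u|\le1$ and $F\le KL^2$. Let $\Gamma$ be given by Theorem A. Then, with constants depending also on $K$,
$$
F\ge\pi L\Phi+\frac{L}{\log L}\,\delta+cM^2-CM-L^{-6}.\tag{4}
$$
If $u$ has no zero in $\Omega$, then $\Phi\le CF/L^2+L^{-7}$.

We first record some facts about curves. Part (c) is the Mañé potential construction of Aubry–Mather theory; compare [CIPP].

**Lemma 1.**

(a) There is $\ell_0>0$ such that $\delta(\gamma)\ge|\gamma|/2$ for all admissible $\gamma$ with $|\gamma|\le\ell_0$.

(b) If $R$ is not attained, then for each $T$ there is $c_T>0$ such that $\delta(\gamma)\ge c_T|\gamma|$ for all admissible $\gamma$ with $|\gamma|\le T$.

(c) There is a Lipschitz function $U$ on $\mathbb R^3$, vanishing outside $\Omega$, such that $U(y)-U(x)\le\delta(\gamma)$ for every path $\gamma$ in $\overline\Omega$ from $x$ to $y$. Consequently $|B/R+\nabla U|\le1$ a.e.

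*Proof.* (a) We have $|\int_\gamma B|\le C|\gamma|^2$. For a loop, subtract a constant from $B$. For an arc, use $B=0$ on $\partial\Omega$.

(b) Otherwise, by (a), there is a maximizing sequence with lengths in $[\ell_0,T]$. A subsequence of the constant-speed parametrizations converges uniformly. Circulation passes to the limit and length is lower semicontinuous, so the limit attains $R$.

(c) Let $U(x)$ be the infimum of $\delta$ over paths in $\overline\Omega$ from $\partial\Omega$ to $x$. A shortest segment from $\partial\Omega$ gives $U\le Cd_\Omega$. Completing any path by a shortest segment to $\partial\Omega$ gives $U\ge-Cd_\Omega$. Concatenation gives the stated inequality. Applying it to short segments gives the remaining claims. ∎

## 3. A weighted planar estimate

Let $D_t$ be the disc of radius $t$ about $0$, and let $Jv=\frac12\operatorname{curl}j(v)$. As in [JS], we express the Jacobian through degrees on level curves of the weight.

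**Lemma 2.** Let $\rho\ge0$ be radial and nonincreasing on $\mathbb R^2$, supported in $\overline D_1$, with $\|\rho\|_{C^2}\le K$. Let $v\in C^1(\overline D_2)$ with $|v|\le1$. Put $\mathcal E=\int_{D_2}e_\eta(v)$ and $\Lambda=|\log\eta|$. Then, for $\eta<\eta_1(K)$,
$$
\Lambda\Big|\int\rho\,Jv\Big|\le\int\rho\,e_\eta(v)+C_K\frac{\mathcal E}{\Lambda}+\eta^{1/20}.
$$
If $v$ has no zero, the first term on the right can be omitted.

*Proof.* View $\rho$ as a function of the radius. Integration by parts gives
$$\int\rho\,Jv=\frac12\int_0^1|\rho'(t)|\oint_{\partial D_t}j(v)\cdot\tau\;dt.\tag{5}$$
This is $O(\mathcal E^{1/2})$, which settles the case $\mathcal E>\Lambda^4$.

Assume $\mathcal E\le\Lambda^4$. Apply Theorem B in $D_2$ with total radius $r_0=\eta^{1/5}$, obtaining centres $a_i$ and degrees $d_i$. Put
$$n=C_0\mathcal E/\Lambda,\qquad d(t)=\sum_{|a_i|<t}d_i,\qquad m=\int_0^1|\rho'||d|\,dt .$$
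Then $|d|\le n\le C\Lambda^3$.

Let $\mathcal G$ be the set of $t\in(0,1)$ for which $\partial D_t$ misses the discs. Its complement has measure at most $2r_0$. For $t\in\mathcal G$, we have $|v|>\frac12$ on $\partial D_t$, the degree there is $d(t)$, and
$$\Big|\oint j(v)\cdot\tau-2\pi d(t)\Big|\le2\oint(1-|v|^2)|\nabla v|\le C\eta\oint e_\eta(v).$$
The other radii contribute at most $C(r_0\mathcal E)^{1/2}$ to (5). Hence
$$\Big|\int\rho\,Jv\Big|\le\pi m+C\eta^{1/10}\Lambda^4.\tag{6}$$
If $v$ has no zero, or if $n<1$, then $d=0$ on $\mathcal G$. In that case $m\le Cnr_0$ and we are done. Assume from now on that $n\ge1$.

The set $\{0\}\cup\{|a_i|:d_i\ne0\}$ has at most $n+1$ elements. Let $t_-$ be its largest element below $t$, and put $\sigma=\sigma(t)=\min(t-t_-,n^{-2})$. Then $d$ is constant on $(t-\sigma,t]$, and
$$\int_0^1\log\frac1{n^2\sigma}\,dt\le2,\qquad|\{\sigma<10r_0\}|\le20nr_0.\tag{7}$$

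Fix $t$ with $\sigma\ge10r_0$. Apply Theorem B again, now in $D_t$ and with total radius $\sigma/5$. The radii of circles meeting a disc of either family form a set of measure at most $3\sigma/5$. So some circle with radius in $(t-\sigma,t-\eta)$ misses both families. The degree on it is $d(t)$, so the second family satisfies $|d(t)|\le D\le n$.

Moreover, each circle of radius $t'<t$ that misses both families carries energy at least $\frac\pi4d(t')^2$. Add this energy to that of the second family. Since $n^2\sigma\le1$, we get
$$
\int_{D_t}e_\eta(v)\ge\pi|d(t)|\Big(\Lambda-3\log n-\log\frac1{n^2\sigma}-C\Big)+\frac\pi4\int_0^td^2-1 .
$$
Multiply by $|\rho'(t)|$, integrate, and use (7):
$$
\int\rho\,e_\eta(v)\ge\pi m\Lambda-3\pi m\log n+\frac\pi4\int_0^1\rho\,d^2\,dt-Cn-C\eta^{1/5}\Lambda^9 .
$$
As $\rho$ is nonnegative and $C^2$, we have $\rho'^2\le C\rho$. Hence $m^2\le C\int_0^1\rho\,d^2\,dt$. Also, for any $\theta>0$,
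$$m\log n\le n+m\log m\le n+\theta m^2+C_\theta m,$$
and $m\le Cn$. Taking $\theta$ small gives $\int\rho\,e_\eta(v)\ge\pi m\Lambda-Cn-C\eta^{1/5}\Lambda^9$. Together with (6), this proves the lemma. ∎

## 4. Mollified cycles

In this section $k$ is a smooth, radial, nonincreasing probability density on $\mathbb R^3$. It is supported in $\overline{\mathbb B}_\sigma$ and satisfies $k\le K\sigma^{-3}$. The radius $\sigma$ is small, and in particular $4\sigma\le\ell_0$.

**Lemma 3.** For every cycle, $\|k*\Gamma\|_{L^1(\Omega_{3\sigma})}\ge\Phi-C\sigma M$.

*Proof.* Let $\nu$ be a smooth compactly supported field which, near $\partial\Omega$, is the outward gradient of the signed distance. The diffeomorphism $T(x)=x+4\sigma\nu(x)$ maps the complement of $\Omega_{3\sigma}$ outside $\Omega$. Pull back the 1-form of Lemma 1(c):
$$X=T^*(B/R+\nabla U)=T^*B/R+\nabla(U\circ T).$$
Then $|X|\le1+C\sigma$, and $X$ vanishes outside $\Omega_{3\sigma}$.

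The function $k*(U\circ T)$ has compact support in $\Omega$, so its gradient has zero circulation on $\Gamma$. Since $B$ is Lipschitz, $|k*T^*B-B|\le C\sigma$. Therefore
$$\int(k*\Gamma)\cdot X=\langle\Gamma,k*X\rangle\ge\Phi-C\sigma M .$$
As $\|k*\Gamma\|_1\le M$, the lemma follows. ∎

**Lemma 4.** Let $a(k)=\int_{\mathbb R}(k*k)(te)\,dt$, where $e$ is a unit vector. For every cycle,
$$\int_{\Omega_{3\sigma}}|k*\Gamma|^2\ge a(k)M-C_K\sigma^{-2}(\delta+\sigma M).$$

*Proof.* Let $\lambda$ be the arclength measure of $\Gamma$, counted with multiplicity. Put
$$f=k*\lambda,\qquad g=|k*\Gamma|\,1_{\Omega_{3\sigma}},\qquad\psi=\min(f,4K\sigma^{-2}).$$
Then $0\le g\le f$, and $\int(f-g)\le\delta+C\sigma M$ by Lemma 3. Pointwise,
$$g^2\ge2g\psi-\psi^2\ge f\psi-8K\sigma^{-2}(f-g).$$
It remains to bound $\int f\psi=\int k*\psi\,d\lambda$ from below.

Parametrize the components by arclength. Call a point $\gamma(t_0)$ *good* if $|\gamma|\ge\ell_0$ and, when $\gamma$ is an arc, $t_0$ is at distance at least $2\sigma$ from the endpoint parameters. By Lemma 1(a), the remaining points have total length at most $2\delta+4\sigma M/\ell_0$.

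For a good point, the function $\int_{-2\sigma}^{2\sigma}k(\cdot-\gamma(t_0+t))\,dt$ is at most $f$ and at most $4K\sigma^{-2}$. It is therefore at most $\psi$, and
$$k*\psi(\gamma(t_0))\ge\int_{-2\sigma}^{2\sigma}(k*k)\big(\gamma(t_0)-\gamma(t_0+t)\big)\,dt\ge a(k).$$
The last inequality holds because a chord is no longer than its arc, and $k*k$ is radial, nonincreasing and supported in $\overline{\mathbb B}_{2\sigma}$. Since $a(k)\le4K\sigma^{-2}$, integrating over the good points completes the proof. ∎

## 5. Proof of Theorem 3

Fix a smooth, radial, nonincreasing probability density $\kappa$ supported in the unit ball, and let $\kappa_s=s^{-3}\kappa(\cdot/s)$. Put
$$r=L^{-30},\quad\eta=\varepsilon/r,\quad\Lambda=\log(r/\varepsilon),\quad j=j(u),\quad j_r=\kappa_r*j,\quad E=\int_\Omega e_\varepsilon(u).$$
Our gauge gives $E\le CF$, and (3) gives $M\le CL$. The kernel $\kappa_r$ has Lipschitz norm $O(r^{-4})$, and $\|(1-|u|^2)A\|_{L^1(\Omega)}\le C\varepsilon F$. So Theorem A yields
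$$|\operatorname{curl}j_r-2\pi\kappa_r*\Gamma|\le Cr\quad\text{in }\Omega_{3r}.\tag{8}$$

**Step 1: scales below $r$.** Fix $x\in\Omega_{3r}$, and remove the local mean current by setting $v(y)=u(y)e^{-ij_r(x)\cdot y}$. Since $|u|\le1$,
$$\kappa_r*e_\varepsilon(v)(x)\le\kappa_r*e_\varepsilon(u)(x)-\tfrac12|j_r(x)|^2.\tag{9}$$
Use coordinates $y=x+r(y',z)$, with the $z$-axis along $\kappa_r*\operatorname{curl}j(v)(x)$. Apply Lemma 2 on each slice $|z|<1$ with the weight $\kappa(\cdot,z)$, and integrate in $z$. This gives
$$
\frac\Lambda2|\kappa_r*\operatorname{curl}j(v)|(x)\le\kappa_r*e_\varepsilon(v)(x)+\frac{C}{\Lambda r^3}\int_{\mathbb B_{3r}(x)}e_\varepsilon(v)+2r^{-2}\eta^{1/20}.\tag{10}
$$

Now integrate over $x\in\Omega_{3r}$. Since $e_\varepsilon(v)\le2e_\varepsilon(u)+|j_r(x)|^2$, the second term on the right contributes at most $CF/L$. Also $j(v)=j-|u|^2j_r(x)$. Hence $\kappa_r*\operatorname{curl}j(v)(x)$ differs from $\operatorname{curl}j_r(x)$ by a function of $x$ whose $L^1$ norm is at most
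$$Cr^{-1}\|1-|u|^2\|_2\|j\|_2\le C\varepsilon F/r.$$
By (8) and Lemma 3, the integral of the left side of (10) is thus at least $\pi\Lambda\Phi-L^{-8}$. With (9) we obtain
$$\pi\Lambda\Phi\le\Big(E-\frac12\int_{\Omega_{3r}}|j_r|^2\Big)+\frac{CF}L+CL^{-8}.\tag{11}$$
If $u$ has no zero, Lemma 2 allows us to omit the term in parentheses. This proves the last assertion of the theorem.

**Step 2: the magnetic field.** Put $Y=(j_r-A)1_{\Omega_{3r}}$. We have
$$\|A-\kappa_r*(1_{\Omega_{3r}}A)\|_{L^2(\Omega)}\le r\|\nabla A\|_2+Cr^{1/3}\|A\|_6 .$$
Therefore $\int_\Omega A\cdot j=\int_{\Omega_{3r}}A\cdot j_r+O(r^{1/3}F)$. Also $\int_\Omega(1-|u|^2)|A|^2\le C\varepsilon F^{3/2}$. Expanding $|\nabla u-iAu|^2$ and using (11), we get
$$\Big(1+\frac CL\Big)F\ge\pi\Lambda\Phi+\frac12\|Y\|_2^2+\frac12\|\operatorname{curl}A\|_2^2-CL^{-8}.\tag{12}$$

**Step 3: scales above $r$.** Suppose first that $\delta>M/2$. Then (3) gives $F\ge\pi L\Phi+2L\delta-L^{-7}$, and (4) follows because $M\le CL$. So assume $\delta\le M/2$.

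Write the Fourier transform of $\kappa$ as $\hat\kappa(|\xi|)$, and let $c_\kappa=\int_0^\infty t\hat\kappa(t)^2dt$. Plancherel's theorem gives, as in Calderón's reproducing formula,
$$\int_0^\infty s\,\|\kappa_s*\operatorname{curl}Y\|_{L^2(\mathbb R^3)}^2\,ds\le c_\kappa\|Y\|_2^2 .$$

For $s\ge r$ put $k_s=\kappa_s*\kappa_r$ and $N(s)=\int_{\Omega_{6s}}|k_s*\Gamma|^2$. By (8), in $\Omega_{6s}$ we have
$$\kappa_s*\operatorname{curl}Y=2\pi k_s*\Gamma-\kappa_s*W,\qquad\|W\|_2^2\le2\|\operatorname{curl}A\|_2^2+Cr^2 .$$
Use the inequality $|a-b|^2\ge(1-s)|a|^2-s^{-1}|b|^2$. For a small fixed $\ell>0$, we find
$$\frac12\|Y\|_2^2+\frac12\|\operatorname{curl}A\|_2^2\ge\frac{2\pi^2}{c_\kappa}\int_r^{2\ell}s(1-s)N(s)\,ds-Cr^2.\tag{13}$$

The kernel $k_s$ satisfies the assumptions of Section 4 with $\sigma=2s$. Since $\hat\kappa(t)^2\ge1-t^2$,
$$a(k_s)=\frac1{2\pi}\int_0^\infty t\,\hat\kappa(st)^2\hat\kappa(rt)^2\,dt\ge\frac{c_\kappa}{2\pi s^2}\Big(1-\frac{Cr^2}{s^2}\Big).$$
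By Lemma 4, the range $r\le s\le\ell$ contributes to (13) at least
$$\int_r^\ell\Big[\pi M\Big(1-Cs-\frac{Cr^2}{s^2}\Big)-C\delta\Big]\frac{ds}s\ge\pi M\log\frac1r-CM-C\delta\log L .$$
For $\ell\le s\le2\ell$, Lemma 3 gives $\|k_s*\Gamma\|_{L^1(\Omega_{6s})}\ge M/4$ if $\ell$ is small enough. By Cauchy–Schwarz, this range contributes at least $cM^2$.

Insert these bounds in (12). Since $M\ge\Phi$ and $\Lambda+\log(1/r)=L$, we obtain
$$F\ge\pi L\Phi+cM^2-CM-C\delta\log L-L^{-7}.$$
On the other hand, (3) reads
$$F\ge\pi L\Phi+\pi L\delta-CM\log L-L^{-7}.$$
The convex combination of these two inequalities, with weight $1/\log L$ on the second, gives (4). ∎

## 6. Consequences for minimizers

From now on $h=H^0+\omega\in[0,2H^0]$. A minimizer satisfies $G\le0$, and hence $F\le CL^2$. It also satisfies $|u|\le1$ and $u\in C^1(\Omega)$.

The following clearing-out lemma is of a standard type; compare [Ch, R2].

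**Lemma 5.** For minimizers with $F\le L^{-4}$, we have $\|1-|u|\|_\infty\to0$ as $\varepsilon\to0$, uniformly in $h$.

*Proof.* The Euler–Lagrange equation for $A$ gives $\|\Delta A\|_2\le CL$. Hence $a=A+hZ$ satisfies $\|a\|_{L^\infty(\Omega)}\le CL$. The map $u$ minimizes, with no boundary condition, the energy obtained from $\int_\Omega e_\varepsilon(u)$ by replacing $\nabla u$ with $\nabla u-iau$.

Let $\mathbb B_s(x)\subset\Omega$ with $s\le L^{-2}$, and put $E(s)=\int_{\mathbb B_s(x)}e_\varepsilon(u)$. The $0$-homogeneous extension of $u|_{\partial\mathbb B_s(x)}$ has energy at most $sE'(s)$. Compare $u$ with this extension, treating the cross terms by Young's inequality with parameter $Ls$. For a.e. $s$,
$$E(s)\le(1+CLs)\,sE'(s)+CLs^2 .$$
So $e^{CLs}(1+E(s)/s)$ is nondecreasing. The same holds for half-balls in a chart that flattens $\partial\Omega$ and is isometric at the centre, since the chart distorts energies by a factor $1+O(s)$.

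Given $x$, use interior balls up to radius $\min(d_\Omega(x),L^{-2})$. If $d_\Omega(x)<L^{-2}/10$, continue with half-balls about the nearest boundary point, starting from radius $4\max(d_\Omega(x),\varepsilon)$. This gives
$$\varepsilon^{-1}\int_{\mathbb B_\varepsilon(x)\cap\Omega}e_\varepsilon(u)\le C(L^2F+L^{-1})\le C/L .$$

After rescaling by $\varepsilon$, the bounded function $u$ solves a Neumann problem for the Laplacian whose right side is bounded in $L^2+\operatorname{div}L^\infty$. It is therefore uniformly Hölder continuous near the origin. Its potential energy tends to zero, so $|u(x)|\to1$ uniformly. ∎

**Proposition 6.** Consider a minimizer.

(i) Either $M\le L^{-6}$, or $\Phi>0$ and both of the following hold:
$$\frac L{\log L}\,\delta+cM^2\le C_1M+2\pi R\omega\Phi+CL^{-6},\tag{14}$$
$$c(L\delta+M^2)\le CM\log L+2\pi R\omega\Phi+CL^{-6}.\tag{15}$$

(ii) If $M=O(L^{-6})$, then $u$ has no zero.

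(iii) If $\min G\le-1$, then $u$ has a zero in $\Omega$.

*Proof.* By (2) and Theorem A,
$$0\ge G=F-\pi L\Phi-2\pi R\omega\Phi+O(L^{-7}),\tag{16}$$
where $\pi L+2\pi R\omega=2\pi Rh\in[0,2\pi L]$.

If $\Phi\le0$, then $F=O(L^{-7})$, and (3) gives $M\le L^{-6}$. Otherwise (14) follows from (4), and (15) follows from the average of (3) and (4).

If $M=O(L^{-6})$, then (16) gives $F=O(L^{-5})$, and Lemma 5 applies.

If $u$ has no zero, then (16) and the last assertion of Theorem 3 give $G\ge(1-C/L)F-CL^{-6}>-1$. ∎

## 7. Test configurations

We use the Biot–Savart field, as in [RSS2].

**Lemma 7.** Let $\Gamma$ be a finite sum of closed Lipschitz curves in $\Omega$, each of length at least $\varepsilon$, with $M\le L^2$. Suppose that, for some $P\ge1$,
$$I(\Gamma):=\iint_{\Gamma\times\Gamma}\frac{ds\,ds'}{\max(|y-y'|,\varepsilon)}\le M(2L+P).$$
Then $\min G\le\pi L\delta+CPM-2\pi R\omega\Phi+o(1)$.

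*Proof.* Let $b(x)=\frac12\int_\Gamma\tau\times(x-y)\,|x-y|^{-3}ds$, where $\tau$ is the unit tangent. Then $\operatorname{curl}b=2\pi\Gamma$. The periods of $b$ are $2\pi$ times linking numbers, so $b=\nabla\varphi$ off $\Gamma$, with $e^{i\varphi}$ single-valued. Take $A=0$ and
$$u=\chi e^{i\varphi},\qquad\chi=\min\big(1,(\operatorname{dist}(\cdot,\Gamma)/\varepsilon-1)_+\big).$$
The set $\{\chi<1\}$ has volume at most $C\varepsilon^2M$.

Let $b_\varepsilon$ be the average of $b$ over spheres of radius $\varepsilon$. As $b$ is harmonic off $\Gamma$, we have $b=b_\varepsilon$ where $\chi>0$. By Newton's theorem, the twice-averaged Coulomb kernel lies between $0$ and $1/\max(|x|,\varepsilon)$. Hence $\frac12\|b_\varepsilon\|_2^2\le\frac\pi2I(\Gamma)$, and so $F\le\pi LM+CPM$.

Finally, $\int_{\{\chi<1\}}|b|\le CM(\varepsilon^2M)^{1/3}$. Therefore
$$h\langle\mu,B\rangle=h\int_\Omega\chi^2\,b\cdot Z=2\pi hR\Phi+o(1).$$
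Now use (2). ∎

If a unit-speed curve in $\Omega$ minimizes $\delta$ under local variations, its first variation gives
$$\gamma''=R^{-1}Z(\gamma)\times\gamma'.\tag{17}$$
In particular, it is $C^2$ with bounded curvature.

**Lemma 8.** If $R$ is attained, then $\min G\le C-c\omega$ for $\omega\ge0$.

*Proof.* Let $\gamma$ be admissible with $\delta(\gamma)=0$. Whenever $\gamma$ is split into admissible pieces, each piece has $\delta=0$. We may thus assume that $\gamma$ is a loop in $\Omega$, or an arc with interior in $\Omega$. It solves (17). If it intersects itself in $\Omega$, it contains a simple loop. This loop is again optimal, hence $C^2$ as a closed curve, and we replace $\gamma$ by it.

Suppose we are left with an arc $\gamma:[0,T]\to\overline\Omega$. Replacing $\gamma|_{[0,t]}$ by a shortest segment from $\partial\Omega$ gives $t\le d_\Omega(\gamma(t))+Ct^2$. So $\gamma$ meets $\partial\Omega$ orthogonally at $t=0$, and likewise at $t=T$. The endpoints are distinct. Otherwise $|\gamma(t)-\gamma(T-t)|\le Ct^2$, and closing $\gamma|_{[t,T-t]}$ by a segment would give $\delta\le-2t+Ct^2<0$.

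In all cases, $\gamma$ is the intersection with $\overline\Omega$ of an embedded $C^2$ loop $\tilde\gamma\subset\mathbb R^3$ transverse to $\partial\Omega$. Use the configuration in the proof of Lemma 7 for $\tilde\gamma$.

At small distance $t$ from $\tilde\gamma$, comparison with the tangent line gives $|b|\le1/t+C\log(1/t)$. The part in $\Omega$ of the surface at distance $t$ has area at most $2\pi t(|\gamma|+Ct)$. Thus $F\le\pi|\gamma|L+C$. Since $h\langle\mu,B\rangle=2\pi hR|\gamma|+o(1)$, the lemma follows. ∎

**Lemma 9.** Suppose $R$ is not attained. For every small $\lambda>0$ there is a closed curve $\Gamma\subset\Omega$ with
$$c\le M\le C\lambda^{-2},\qquad\delta\le C\lambda^2,\qquad I(\Gamma)\le M(2L+C\lambda^{-2}).$$

*Proof.* **An infinite optimal curve.** For a path from $x$ to $y$, call $\delta(\gamma)-U(y)+U(x)$ its *excess*. The excess is nonnegative and additive, and it equals $\delta$ on admissible curves.

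By Lemma 1(b), the lengths in a maximizing sequence tend to infinity. Its curves therefore contain subarcs whose lengths tend to infinity and whose excesses tend to zero. A subsequence converges locally uniformly to a $1$-Lipschitz curve $\gamma:[0,\infty)\to\overline\Omega$ with
$$t'-t=\Phi(\gamma|_{[t,t']})+U(\gamma(t'))-U(\gamma(t))\quad\text{for }t<t'.\tag{18}$$
By Lemma 1(c), $\gamma$ has unit speed and zero excess. Since $R$ is not attained, $\gamma$ meets $\partial\Omega$ at most once. After a shift of parameter, it lies in $\Omega$ and solves (17).

For $t\ge1$, the curve stays away from $\partial\Omega$. Indeed, suppose $d=d_\Omega(\gamma(t))$ and $s$ are small. Bounded curvature gives
$$d_\Omega(\gamma(t-s))+d_\Omega(\gamma(t+s))\le2d+Cs^2.$$
As $|B|+|U|\le Cd_\Omega$, identity (18) gives $2s\le C(d+s^2)$. Fixing $s$ small yields $d\ge c$.

**The first near return.** Fix a small $a>0$ such that $\gamma'$ turns by at most $1/10$ in time $8a$. Let $t_2$ be the first time for which there is $t_1\in[2,t_2-4a]$ with $|\gamma(t_2)-\gamma(t_1)|\le\lambda$.

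Points of $\gamma|_{[2,t_2]}$ whose parameters differ by at least $4a$ are at least $\lambda$ apart. Consequently, points sampled at parameter spacing $2\lambda$ are $\lambda$-separated. By volume comparison,
$$\operatorname{length}\big(\gamma|_{[2,t_2]}\cap\mathbb B_s(x)\big)\le Cs^3\lambda^{-2}\quad\text{for all }x\text{ and all }s\ge\lambda/2.\tag{19}$$
In particular $t_2$ is finite, and $8a<t_2-t_1\le C\lambda^{-2}$.

**Closing.** Take $\zeta\in C_c^\infty(-a,a)$ with $0\le\zeta\le1=\zeta(0)$, and put
$$\tilde\gamma(t)=\gamma(t)+\tfrac12\big(\zeta(t-t_1)-\zeta(t-t_2)\big)\big(\gamma(t_2)-\gamma(t_1)\big).$$
Since $\gamma$ is critical for $\delta$ and $Z\in C^1$, the excess of $\tilde\gamma|_{[t_1-a,t_2+a]}$ is $O(\lambda^2)$. This path contains the closed curve $\Gamma=\tilde\gamma|_{[t_1,t_2]}$, so $\delta(\Gamma)\le C\lambda^2$.

The curve $\Gamma$ has bounded curvature except at one corner. The turning angle there tends to zero with $\lambda$, since otherwise cutting the corner would make $\delta$ negative.

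**The double integral.** Consider first pairs at cyclic parameter distance at least $4a$. At most one point of such a pair has been moved, and by at most $\lambda/2$. The two points are thus at least $\lambda/2$ apart. By (19), these pairs contribute at most $CM\lambda^{-2}$ to $I(\Gamma)$.

For the remaining pairs, let $s$ be the arclength between the points. If the corner is not between them, the chord is at least $s-Cs^2$, and these pairs contribute at most $M(2L+C)$. If the corner is between them, the chord is at least $s/2$, and these pairs contribute $O(1)$ in total. ∎

## 8. Proofs of Theorem 1 and the Corollary

*Proof of Theorem 1.* Part (c) follows from Proposition 6(i), since (14) gives $cM^2\le C(1+\omega_+)M+CL^{-6}$.

Next suppose $2\pi R\omega\le-(C_1+1)$. Writing $C_1M=C_1\Phi+C_1\delta$ in (14) gives $M=\Phi+\delta\le CL^{-6}$. By Proposition 6(ii), the minimizer has no zero. Hence $H^-\ge H^0-C$.

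If $R$ is attained, Lemma 8 and Proposition 6(iii) give $H^+\le H^0+C$.

Suppose $R$ is not attained. Lemmas 7 and 9 with $\lambda=L^{-1/4}$ give, for $\omega\ge0$,
$$\min G\le M\big(C\sqrt L-\pi R\omega\big)+o(1),$$
where $M\ge c$ is the length of the test curve. Hence $H^+\le H^0+C\sqrt L$.

Now fix any $K$ and let $\omega\le K$. By (c), the cycle of a minimizer has length at most some $T=T(K)$. Lemma 1(b) gives $\delta\ge c_TM$. For small $\varepsilon$, (14) then forces $M=O(L^{-6})$. Thus $H^-\ge H^0+K$ for all small $\varepsilon$.

In both cases $H^+<2H^0$, which implies $H^-\le H^+$. ∎

*Proof of the Corollary.* By uniqueness of the Meissner state, $Z$ is axisymmetric and azimuthal. Averaging over the rotations and reflections that fix the axis, we may take $B$ axisymmetric with no azimuthal component.

Rotating each point of a curve into a fixed meridian half-plane then preserves circulation and does not increase length. So it suffices to consider curves in the section $S$ of $\Omega$ by a plane through the axis. This section is a Jordan domain.

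Approximating by polygonal curves and splitting them, we may further restrict to simple loops and simple crosscuts of $S$. By Stokes' theorem, their circulations are at most $\int_S|Z|$. Hence some maximizing sequence has bounded length. By Lemma 1(b), $R$ is attained, and Theorem 1(b) applies. ∎

## 9. Proof of Theorem 2

**The applied field.** Embed $(\mathbb R/\mathbb Z)^2\times[-1,1]$ smoothly in $\Omega$, with coordinates $(\theta_1,\theta_2,t)$. Choose $\beta\in C_c^\infty(-1,1)$ with $0\le\beta\le1-t^2$, and with $\beta=1-t^2$ for $|t|\le\frac12$. Define
$$V=\partial_{\theta_1}+\alpha\,\partial_{\theta_2},\qquad B=\beta(t)\frac V{|V|},\qquad Z=\operatorname{curl}B,\qquad H=\operatorname{curl}Z+\mathbb PB .$$
Here $\mathbb P$ is the $L^2(\mathbb R^3)$ projection onto divergence-free fields.

The field $H$ is smooth and divergence-free. The field $Z$ is divergence-free and compactly supported in $\Omega$, and
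$$\operatorname{curl}(\operatorname{curl}Z-H)+Z=0.$$
So $(\phi_0,A_0)=(0,Z)$ solves the Euler–Lagrange equations of the convex problem defining the Meissner state. Thus $B$ is the field of the isoflux problem for $H$.

Dirichlet's theorem provides $q\le L^{1/3}$ with $\|q\alpha\|\le L^{-1/3}$. Hence $1\le w\le2L^{1/3}$.

**Upper bound.** Let $q_0$ realize $w$, and let $p_0$ be an integer nearest to $q_0\alpha$. For a positive multiple $(q,p)$ of $(q_0,p_0)$, consider the torus link
$$\Gamma=\{t=0,\ q\theta_2-p\theta_1\in\mathbb Z\},$$
oriented by increasing $\theta_1$. Its length $M$ is comparable to $q$. On $\Gamma$ we have $1-B\cdot\tau\le C|\alpha-p/q|^2\le Cw/L$, which tends to zero. Since $|B|\le1$, it follows that $R=1$ and $L\delta\le CwM$.

Seen from one of its points, $\Gamma$ consists of $q$ strands, parametrized by the increment $s\in[-\frac12,\frac12]$ of $\theta_1$. The strand through the point contributes at most $2L+C$ to the inner integral in $I(\Gamma)$. The others, indexed by $0<|i|\le q/2$, lie at distance at least $c(|s|+|i|/q)$. They contribute at most $C\sum_i\log(Cq/|i|)\le Cq$.

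Lemma 7 now gives, for $\omega\ge0$,
$$\min G\le M(Cw+Cq-\pi\omega)+o(1).$$
Let $\omega\ge C_2w$ with $C_2$ large. We can then choose $q$ between $c_2\omega/2$ and $c_2\omega$, with $c_2$ small. This gives $\min G\le-c\omega^2\le-1$, and hence $H^+\le H^0+C_2w$.

For a minimizer, (4) and (16) give $G\ge-C(1+\omega)M-CL^{-6}$. Therefore $M\ge c\omega$ in this range.

**Lower bound.** Since $|B|\le1$,
$$1-B\cdot\tau\ge\max\big(1-|B|,\ \tfrac12|\tau-B|^2\big).$$
We claim that every admissible curve satisfies one of two alternatives:
$$\delta(\gamma)\ge c\min(1,|\gamma|),\tag{20}$$
or there is an integer $q\ge1$ with
$$c|\gamma|\le q\le C|\gamma|,\qquad\delta(\gamma)\ge c|\gamma|\,\|q\alpha\|^2/q^2.\tag{21}$$

If $\gamma$ is not contained in $\{|t|<\frac12\}$, then (20) holds, because $|B|\le15/16$ outside $\{|t|<\frac14\}$.

Otherwise $\gamma$ is closed. Its periods $q=\int_\gamma d\theta_1$ and $p=\int_\gamma d\theta_2$ are integers, with $|q|\le C|\gamma|$. Along $\gamma$ we have $d\theta_1(B)\ge c$ and $(d\theta_2-\alpha\,d\theta_1)(B)=0$. Cauchy–Schwarz, applied to $\tau-B$, gives
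$$q\ge c|\gamma|-C\sqrt{|\gamma|\,\delta(\gamma)},\qquad|p-\alpha q|\le C\sqrt{|\gamma|\,\delta(\gamma)}.$$
So either $\delta(\gamma)\ge c|\gamma|$, or (21) holds. This proves the claim.

Since $w\le2L^{1/3}$, both alternatives imply $L\delta(\gamma)+|\gamma|^2\ge cw|\gamma|$. Summing over components, every cycle satisfies $L\delta+M^2\ge cwM$. Inequality (15) becomes
$$M\,(cw-C\log L-2\pi\omega_+)\le CL^{-6}.$$
If $w$ exceeds a large multiple of $\log L$, Proposition 6(ii) gives $H^-\ge H^0+cw$. Otherwise the required bound $H^-\ge H^0+cw-C\log L$ follows from Theorem 1(a).

**Badly approximable slopes.** Suppose $\|q\alpha\|\ge c/q$ for all $q\ge1$. Then $w\ge\min_q(q+cLq^{-4})\ge cL^{1/5}$. Dirichlet's theorem gives $q\le L^{1/5}$ with $\|q\alpha\|\le L^{-1/5}$. Such a $q$ is at least $cL^{1/5}$, so $w\le CL^{1/5}$. This proves the stated bounds on $H^\pm$.

It remains to bound $M$ from below for a minimizer with a zero. For $\omega\ge C_2w$ we already have $M\ge c\omega\ge cL^{1/5}$. For $\omega\le C_2w$, note that (20) and (21) give $\delta\ge cM(1+M)^{-4}$ for every cycle. Then (15) yields
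$$M\big(cL(1+M)^{-4}-CL^{1/5}\big)\le CL^{-6}.$$
If $M$ were below a sufficiently small multiple of $L^{1/5}$, this would force $M=O(L^{-6})$. By Proposition 6(ii), the minimizer would then have no zero. ∎
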